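\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{setup}[defn]{Setup}
\newtheorem{ex}[defn]{Example}
\newtheorem{rem}[defn]{Remark}
\newtheorem{question}[defn]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ltb}{b_1^{(2)}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\medim}{medim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\title[The cost of K\"ahler groups]
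{Cheap embeddings from pluriharmonic functions:\\ The cost of K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the cost of the fundamental group of every compact K\"ahler manifold. If such a group is infinite, then its cost is one plus its first $L^2$-Betti number. This answers Gaboriau's question on cost and $L^2$-Betti numbers for all K\"ahler groups, and it extends Gromov's characterisation of surface groups from $L^2$-cohomology to cost.
\end{abstract}

\maketitle

\section{Introduction}

We compute the cost of \emph{K\"ahler groups}, that is, of fundamental groups of compact connected K\"ahler manifolds. The computation combines two ideas:
\begin{enumerate}
\item A group is cheap if its Cayley graph can be moved into a sparse connected random subset. We are free to choose the dynamical system on which this subset depends.
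\item In the K\"ahler setting, a sparse family of level sets of a pluriharmonic function can be joined up at negligible expense, unless the geometry comes from a Riemann surface.
\end{enumerate}

The first idea resembles the degree one case of the cheap embedding principle of Li, L\"oh, Moraschini, Sauer, and Uschold~\cite{LLMSU}. They obtain small targets for amenable groups from Rokhlin towers, and pull these back to groups with an amenable direct factor. For a general K\"ahler group no amenable factor or quotient is available. We pull back a tower from the circle instead, along a \emph{random} circle-valued function on the universal covering.

The second idea is a measured form of the connectedness statement in the Lefschetz hyperplane theorem. We derive it from a Bochner formula in which integration over the manifold is combined with taking expectations.

\subsection{Setup and the problem}

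Let $\Gamma$ be a countable infinite group. A \emph{standard action}~$\alpha$ of~$\Gamma$ is an essentially free measure preserving action on a standard probability space. Its \emph{cost} is the infimum of half the expected degree over all graphings of the orbit relation. We write
\[ \cost(\Gamma) \coloneqq \inf_\alpha \cost(\alpha). \]
Gaboriau~\cite{Gab00,Gab02} proved that
\begin{equation}\label{eq:gab}
  \cost(\Gamma) \geq 1 + \ltb(\Gamma)
\end{equation}
and asked whether equality always holds. The paper~\cite{LLMSU} recalls this question without studying it, and it does not treat K\"ahler groups.

For K\"ahler groups, the right hand side of~\eqref{eq:gab} is understood. We say that a group is \emph{of surface type} if its quotient by some finite normal subgroup is the fundamental group of a closed orientable $2$-orbifold. By work of Gromov~\cite{Gro} and Arapura--Bressler--Ramachandran~\cite{ABR}, a K\"ahler group with~$\ltb > 0$ is of surface type. The problem is to show that all other infinite K\"ahler groups have cost~$1$.

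\subsection{The cost of K\"ahler groups}

\begin{thm}[cost; Theorem~\ref{thm:cost}]\label{thm:costintro}
Let $\Gamma$ be an infinite K\"ahler group. Then
\[ \cost(\Gamma) = 1 + \ltb(\Gamma). \]
If $\Gamma$ is not of surface type, then $\cost(\Gamma) = 1$.
\end{thm}

No residual finiteness or linearity is assumed. For groups with Kazhdan's property~(T), the statement is a theorem of Hutchcroft and Pete~\cite{HP}, which we use. In the absence of property~(T) we prove more.

\begin{thm}[sparse connected subsets; Theorem~\ref{thm:sparse}]\label{thm:sparseintro}
Let $\Gamma$ be an infinite K\"ahler group that does not have property~\textup{(T)} and is not of surface type, and let $\varepsilon > 0$. Then every locally finite Cayley graph of~$\Gamma$ contains a random non-empty connected set of vertices whose law is $\Gamma$-invariant and whose density is at most~$\varepsilon$.
\end{thm}

Theorem~\ref{thm:costintro} also determines the least possible measured embedding dimension of a K\"ahler group in degree~$1$.

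\begin{cor}[Corollary~\ref{cor:medim}]
Every infinite K\"ahler group~$\Gamma$ has a standard action~$\alpha$ with
\[ \ltb(\Gamma) = \medim_1^{\Z}(\alpha) = \cost(\alpha) - 1. \]
\end{cor}

\subsection{Examples}

The fundamental group of every aspherical compact K\"ahler manifold of complex dimension at least~$2$ has cost~$1$ (Example~\ref{ex:aspherical}). This includes the negatively curved manifolds of Mostow--Siu and Deraux, which are not locally symmetric. The equality in Theorem~\ref{thm:costintro} also holds for all groups that are measure equivalent to an infinite K\"ahler group (Example~\ref{ex:ME}).

\subsection{Relation with earlier work}

Apart from Kazhdan groups and groups of surface type, the known cases of Theorem~\ref{thm:costintro} rest mainly on normal subgroups. A group with an infinite finitely generated normal subgroup of infinite index has cost~$1$~\cite{Gab00}. Together with Delzant's description of the BNS invariant~\cite{Del}, which builds on Simpson's Lefschetz theorem~\cite{Sim}, this covers the K\"ahler groups that virtually have infinite abelianisation; see also Friedl--Vidussi~\cite{FV}. Lattices in~$\mathrm{PU}(n,1)$ then follow by measure equivalence. To our knowledge, no general result was available for K\"ahler groups that have neither property~(T) nor a finite index subgroup with infinite abelianisation.

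There is a parallel for finite coverings. Lackenby~\cite{Lac} showed that positive rank gradient and the failure of property~$(\tau)$ force a virtual splitting, and Gromov--Schoen~\cite{GS} related splittings of K\"ahler groups to fibrations over curves. Our proof uses neither finite coverings nor trees.

Several of our tools are borrowed. The equivariant harmonic maps are those of Mok~\cite{Mok} and Korevaar--Schoen~\cite{KS}, and the passage to Gaussian systems follows Connes--Weiss~\cite{CW}. The Bochner technique is due to Siu~\cite{Siu}. The use of Stokes' theorem to make holomorphic $1$-forms proportional goes back to~\cite{Gro,ABR} and Napier--Ramachandran~\cite{NR}. Sparse connected subsets are the route to cost~$1$ in~\cite{HP}. Joining sets that meet in infinitely many places is the mechanism behind Gaboriau's normal subgroup criterion and the work of Fr\k{a}czyk--Mellick--Wilkens~\cite{FMW}. The new step is Proposition~\ref{prop:bochner}: a Schr\"odinger equation whose potential is the trace of a sparse closed positive form has solutions that are constant along a holomorphic foliation.

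\subsection{Open problems}

We do not settle Gaboriau's question beyond K\"ahler groups and groups measure equivalent to them. Moreover, our results concern the infimum over all actions. They do not compute the cost of a Bernoulli shift or of a given profinite action.

\begin{question}
Let $\Gamma$ be an infinite residually finite K\"ahler group that is not of surface type. Does the action of~$\Gamma$ on its profinite completion have cost~$1$?
\end{question}

\begin{question}
Does equality hold in~\eqref{eq:gab} for all infinite fundamental groups of smooth quasi-projective varieties?
\end{question}

\tableofcontents

\part{A dynamical criterion}

This part uses no complex geometry. It reduces cost~$1$ to the construction of a sparse random set whose components overlap infinitely in a weak sense.

\section{Sparse connected subsets}\label{sec:sparse}

We first pass from sparse connected subsets to cost. We then explain how to connect a sparse subset without increasing its density by much.

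\begin{setup}\label{setup:group}
Let $\Gamma$ be an infinite group and let $S \subset \Gamma \setminus \{1\}$ be a finite symmetric generating set. The Cayley graph has the edges~$\{\gamma, \gamma s\}$ with~$s \in S$, and $d$ is the word metric. The \emph{clusters} of a subset~$B \subset \Gamma$ are the connected components of the subgraph induced on~$B$. A random object is \emph{stationary} if its law is invariant under~$\Gamma$. For a tuple of objects, this refers to the joint law.
\end{setup}

\begin{rem}[mass transport]\label{rem:mtp}
If $(M(\gamma,\gamma'))_{\gamma,\gamma' \in \Gamma}$ is a stationary family of random variables with values in~$[0,\infty]$, then $\E M(1,\gamma) = \E M(\gamma^{-1},1)$. Hence
\[ \E \sum_{\gamma \in \Gamma} M(1,\gamma) = \E \sum_{\gamma \in \Gamma} M(\gamma,1). \]
\end{rem}

\subsection{Cheaply connected groups}

\begin{defn}[cheaply connected]
The group~$\Gamma$ is \emph{cheaply connected} if, for every~$\varepsilon > 0$, there is a stationary random subset~$C \subset \Gamma$ that is almost surely non-empty and connected and satisfies~$\Prob(1 \in C) \leq \varepsilon$.
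\end{defn}

This notion does not depend on~$S$. To change the generating set, one replaces~$C$ by its $r$-neighbourhood, with $r$ depending only on the two generating sets. This multiplies the density by at most a constant.

\begin{prop}\label{prop:cheapcost}
In the situation of Setup~\ref{setup:group}, if $\Gamma$ is cheaply connected, then $\cost(\Gamma) = 1$.
\end{prop}
\begin{proof}
Let $C$ be as in the definition, and fix an enumeration of~$\Gamma$. For~$\gamma \notin C$, let $c(\gamma) \coloneqq \gamma g$, where $g$ is the first group element with~$\gamma g \in C$. Consider the graph on~$\Gamma$ that consists of the Cayley edges inside~$C$ and the edges~$\{\gamma, c(\gamma)\}$ for~$\gamma \notin C$. It is connected and depends equivariantly on~$C$. By mass transport, the expected degree of~$1$ is at most~$\#S \cdot \varepsilon + 2$.

Let $\alpha$ be the product of a Bernoulli shift with the action on the space of subsets of~$\Gamma$, equipped with the law of~$C$. This is a standard action, and our graph defines a graphing of its orbit relation. Thus $\cost(\alpha) \leq 1 + \#S \cdot \varepsilon/2$. Letting~$\varepsilon \to 0$ and using~\eqref{eq:gab} proves the claim.
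\end{proof}

\subsection{Connecting clusters with infinite overlap}

In the following, $\pi$ denotes an unordered pair of distinct clusters.

\begin{prop}[overlap criterion]\label{prop:overlap}
In the situation of Setup~\ref{setup:group}, let $(B,w)$ be stationary, where $B \subset \Gamma$ is almost surely non-empty and $w$ assigns a number~$w_\gamma(\pi) \in [0,\infty)$ to each~$\gamma \in \Gamma$ and each pair~$\pi$ of clusters of~$B$. Suppose that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $m \coloneqq \E \sum_\pi w_1(\pi)$ is finite;
\item almost surely, $\sum_{\gamma \in \Gamma} w_\gamma(\pi) = \infty$ for every~$\pi$.
\end{enumerate}
Then, for every~$\delta > 0$, there is a stationary, almost surely non-empty and connected subset~$C \subset \Gamma$ with
\[ \Prob(1 \in C) \leq \Prob(1 \in B) + \delta \cdot m. \]
\end{prop}
\begin{proof}
For~$\pi = \{A,A'\}$, we set
\[ \ell_\gamma(\pi) \coloneqq 1 + d(\gamma,A) + d(\gamma,A')
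   \quad\text{and}\quad
   Z(\pi) \coloneqq \sum_{\gamma \in \Gamma} \frac{w_\gamma(\pi)}{\ell_\gamma(\pi)} \in (0,\infty]. \]

\emph{The sums~$Z(\pi)$ are infinite.}
Consider the stationary family
\[ M(\gamma,\gamma') \coloneqq \sum_{\pi \colon Z(\pi) < \infty}
   w_\gamma(\pi) \cdot \frac{w_{\gamma'}(\pi)}{\ell_{\gamma'}(\pi) \cdot Z(\pi)}. \]
We have $\E \sum_{\gamma'} M(1,\gamma') \leq m$. By mass transport, almost surely $\sum_\gamma M(\gamma,\gamma')$ is finite for every~$\gamma'$. If some~$Z(\pi)$ were finite, then (ii) would make this sum infinite for any~$\gamma'$ with~$w_{\gamma'}(\pi) > 0$. So almost surely $Z(\pi) = \infty$ for all~$\pi$.

\emph{Adding paths.}
Given~$(B,w)$, we select the pairs~$(\gamma,\pi)$ independently, with probability $\min\{1, \delta \cdot w_\gamma(\pi)/\ell_\gamma(\pi)\}$. For each selected~$(\gamma,\{A,A'\})$, we add to~$B$ a shortest path from~$\gamma$ to~$A$ and a shortest path from~$\gamma$ to~$A'$. Ties are broken by the lexicographic order on words in~$S$. The resulting set~$C$ is stationary.

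Since $Z(\pi) = \infty$, the second Borel--Cantelli lemma shows that almost surely every~$\pi$ is selected at some~$\gamma$. Hence $C$ is connected. The two paths for~$(\gamma,\pi)$ have at most $\ell_\gamma(\pi)$ vertices in total. So the expected number of vertices added by the pairs with~$\gamma = 1$ is at most~$\delta m$. By mass transport, the vertex~$1$ lies on an added path with probability at most~$\delta m$.
\end{proof}

\part{K\"ahler groups}

We now produce the input for Proposition~\ref{prop:overlap}. After some preliminaries (Section~\ref{sec:forms}), we construct the sparse set (Section~\ref{sec:tower}) and attach a function to each of its clusters (Section~\ref{sec:potentials}). The main theorems follow in Section~\ref{sec:proof}, and Section~\ref{sec:examples} contains consequences.

\section{Stationary forms}\label{sec:forms}

We fix conventions and record a version of Stokes' theorem for random forms.

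\begin{setup}\label{setup:kaehler}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension~$n \geq 2$ whose fundamental group~$\Gamma$ is infinite. Let $Y$ be the universal covering, with the lifted form~$\omega$ and a base point~$o$. We fix a compact set~$D \subset Y$ with~$\Gamma \cdot D = Y$ and use the generating set
\[ S \coloneqq \{\gamma \in \Gamma \setminus \{1\} \mid \gamma D \cap D \neq \emptyset\}. \]
\end{setup}

We write $d^c \coloneqq i(\bar\partial - \partial)$. For a real function~$f$, we then have $dd^c f = 2i\,\partial\bar\partial f$ and $df \wedge d^c f = 2i\,\partial f \wedge \bar\partial f$. The trace~$\Lambda\beta$ of a real $(1,1)$-form~$\beta$ is defined by $\Lambda\beta \cdot \omega^n = n\,\beta \wedge \omega^{n-1}$. As $\omega$ is K\"ahler, $\Delta \coloneqq \Lambda dd^c$ is a positive constant multiple of~$\operatorname{div}\operatorname{grad}$.

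\begin{rem}[pointwise inequalities]\label{rem:pointwise}
Let $\beta$ be a real $(1,1)$-form and let $f,g$ be real functions. At every point:
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\Lambda\beta = 0$, then $\beta \wedge \beta \wedge \omega^{n-2} \leq 0$, with equality only if~$\beta = 0$. Indeed, the eigenvalues of~$\beta$ satisfy $\sum_{j \neq k} \lambda_j\lambda_k = -\sum_j \lambda_j^2$.
\item We have $df \wedge d^c f \wedge dg \wedge d^c g \wedge \omega^{n-2} \geq 0$, with equality if and only if $\partial f \wedge \partial g = 0$.
\end{enumerate}
\end{rem}

\begin{defn}[moderate]
A random smooth form on~$Y$ is \emph{moderate} if its $C^k$-norm on~$K$ has finite moments of all orders, for every~$k$ and every compact~$K \subset Y$.
\end{defn}

Sums, products, and derivatives of moderate forms are moderate. If $\zeta$ is a stationary moderate form of top degree, then $\E\zeta$ is $\Gamma$-invariant and thus descends to~$X$. We set
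\[ \av{\zeta} \coloneqq \int_X \E\zeta. \]

\begin{lem}\label{lem:stokes}
Let $\eta$ and $\zeta$ be stationary moderate forms of degree $2n-1$ and~$2n$, respectively.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\av{d\eta} = 0$.
\item If $\zeta \geq 0$ and $\av{\zeta} = 0$, then almost surely $\zeta$ vanishes identically.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The form~$\E\eta$ is smooth and descends to~$X$, and $d\,\E\eta = \E\,d\eta$ by dominated convergence. So Stokes' theorem on~$X$ applies.

(ii) We have~$\E\zeta = 0$. Hence $\int_Y \zeta = 0$ almost surely, and $\zeta$ is continuous.
\end{proof}

\section{A random tower}\label{sec:tower}

The failure of property~(T) gives a random pluriharmonic function. Reducing a small multiple of it modulo~$1$ yields a stationary map to the circle, and the preimage of a short arc is our sparse set.

\subsection{A Gaussian pluriharmonic function}

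\begin{thm}[Mok~\cite{Mok}, Korevaar--Schoen~\cite{KS}]\label{thm:harmonic}
Let $X$ be a closed connected Riemannian manifold such that $\pi_1(X)$ does not have property~\textup{(T)}. Then there are an affine isometric action of~$\pi_1(X)$ on a separable real Hilbert space~$\mathcal H$ and a non-constant smooth equivariant harmonic map~$\widetilde X \to \mathcal H$.
\end{thm}

\begin{prop}\label{prop:gauss}
In the situation of Setup~\ref{setup:kaehler}, suppose that $\Gamma$ does not have property~\textup{(T)}. Then there is a moderate random function~$G \colon Y \to \R$ with~$G(o) = 0$ such that $dG$ is stationary and, almost surely, $G$ is non-constant and $dd^c G = 0$.
\end{prop}
\begin{proof}
Let $h \colon Y \to \mathcal H$ be as in Theorem~\ref{thm:harmonic}, and let $(h_j)_j$ be the coordinates of~$h - h(o)$ in an orthonormal basis. These are harmonic functions, and $\sum_j \|h_j\|^2_{L^2(K)} < \infty$ for every compact~$K$. Let $(g_j)_j$ be independent standard normal variables. Then
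\[ G \coloneqq \sum_j g_j h_j \]
converges almost surely in each~$L^2(K)$. Its $L^2(K)$-norm has moments of all orders, being the norm of a Gaussian vector. By the interior estimates for harmonic functions, the series converges in~$C^\infty_{\mathrm{loc}}$, and $G$ is harmonic and moderate.

The increments of~$G$ are centred Gaussian, and their covariances are the inner products of the increments of~$h$. These are $\Gamma$-invariant, so $dG$ is stationary. If $h(y) \neq h(o)$, then $G(y) \neq 0$ almost surely. Thus $G$ is almost surely non-constant.

Finally, $\beta \coloneqq dd^c G$ satisfies~$\Lambda\beta = 0$ and
\[ \beta \wedge \beta \wedge \omega^{n-2} = d\bigl(d^c G \wedge \beta \wedge \omega^{n-2}\bigr). \]
Remark~\ref{rem:pointwise}~(i) and Lemma~\ref{lem:stokes} show that $\beta = 0$ almost surely.
\end{proof}

\subsection{The sparse set}

\begin{setup}\label{setup:tower}
In the situation of Proposition~\ref{prop:gauss}, let $\varepsilon \in (0,1/2)$. Let $\theta$ be uniformly distributed on~$\R/\Z$ and independent of~$G$. Let $\rho \colon \R/\Z \to [0,1]$ be a smooth function with~$\rho(0) > 0$ and with support in~$[-\varepsilon,\varepsilon]$. We define
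\begin{align*}
  u &\coloneqq \theta + \varepsilon G \colon Y \to \R/\Z,
  & \Theta &\coloneqq dG \wedge d^c G, \\
  T &\coloneqq \rho(u) \cdot \Theta,
  & B &\coloneqq \{\gamma \in \Gamma \mid \gamma D \cap \supp T \neq \emptyset\}.
\end{align*}
\end{setup}

Since $du = \varepsilon\,dG$, the objects $\Theta$, $T$, and~$B$ depend equivariantly on~$u$.

\begin{prop}\label{prop:tower}
In the situation of Setup~\ref{setup:tower}, the following hold:
\begin{enumerate}[label=\textup{(\roman*)}]
\item The random map~$u$ is stationary.
\item The $(1,1)$-forms $\Theta$ and~$T$ are closed, semi-positive, and moderate.
\item We have $\Prob(1 \in B) \leq \varepsilon \cdot (2 + \E \osc_D G)$, where $\osc_D G \coloneqq \max_D G - \min_D G$.
\item Almost surely, $B$ is non-empty.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The map~$u$ is determined by the pair~$(dG,\theta)$. The translate~$u \circ \gamma$ is determined in the same way by~$(\gamma^* dG,\ \theta + \varepsilon G(\gamma o))$. Here the second entry is uniformly distributed and independent of~$G$. So the two pairs have the same law.

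(ii) We have $d\Theta = 0$ because $dd^c G = 0$, and $d(\rho(u)) \wedge \Theta = 0$ because $d(\rho(u))$ is a multiple of~$dG$. The other two properties are clear.

(iii) If $1 \in B$, then $\theta$ lies in~$[-\varepsilon,\varepsilon] - \varepsilon G(D)$. Given~$G$, this set is contained in an arc of length~$2\varepsilon + \varepsilon \osc_D G$.

(iv) Consider the invariant event that $u$ omits the value~$0$. On this event, let $v \colon Y \to (0,1)$ be the lift of~$u$; on its complement, let~$v \coloneqq 0$. The form~$v\,d^c G \wedge \omega^{n-1}$ is stationary and moderate. Its differential is $\varepsilon\,\Theta \wedge \omega^{n-1} \geq 0$ on the event and zero otherwise. By Lemma~\ref{lem:stokes}, $G$ is constant almost surely on the event, which therefore has probability zero.

So almost surely $\rho(u) > 0$ on a non-empty open set. The non-constant pluriharmonic function~$G$ is not constant on this set. Hence $T \neq 0$.
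\end{proof}

\section{Potentials of clusters}\label{sec:potentials}

We associate a positive function with each cluster of~$B$, in such a way that the sum of these functions is at most~$1$. The K\"ahler condition then forces each of them to be constant along the complex leaves defined by~$\partial G$. Throughout this section, we work in Setup~\ref{setup:tower}.

\subsection{Construction}

For a cluster~$A$ of~$B$, let
\[ K_A \coloneqq \supp T \cap \bigcup_{\gamma \in A} \gamma D. \]
These sets are non-empty and closed, and they form a locally finite cover of~$\supp T$. They are pairwise disjoint: if $\gamma D \cap \gamma' D$ meets~$\supp T$, then $\gamma$ and~$\gamma'$ lie in~$B$ and are equal or adjacent. Thus each~$K_A$ is open and closed in~$\supp T$.

Let $T_A$ be equal to~$T$ on~$K_A$ and to zero elsewhere. Near any point, $T_A$ coincides with~$T$ or with~$0$. So $T_A$ is a smooth, closed, semi-positive, non-zero $(1,1)$-form, and $T = \sum_A T_A$. We write
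\[ V \coloneqq \Lambda T \geq 0
   \quad\text{and}\quad
   V_A \coloneqq \Lambda T_A \geq 0. \]

\begin{lem}\label{lem:potential}
For every set~$\mathcal A$ of clusters, the equation
\[ (-\Delta + V)\,\varphi = \sum_{A \in \mathcal A} V_A \]
has a smallest non-negative smooth solution~$\varphi_{\mathcal A}$ on~$Y$. Writing $\varphi_A \coloneqq \varphi_{\{A\}}$, we have
\[ \varphi_A > 0
   \quad\text{and}\quad
   \varphi_{\mathcal A} = \sum_{A \in \mathcal A} \varphi_A \leq 1. \]
\end{lem}
\begin{proof}
Let $Y_1 \subset Y_2 \subset \cdots$ be an exhaustion of~$Y$ by relatively compact domains with smooth boundary. As $V \geq 0$, the equation has a unique solution~$\varphi^j_{\mathcal A}$ on~$Y_j$ with boundary value~$0$. The constant function~$1$ is a supersolution. So the maximum principle gives
\[ 0 \leq \varphi^j_{\mathcal A} \leq \varphi^{j+1}_{\mathcal A} \leq 1 \quad\text{on } Y_j. \]
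It also shows that $\varphi^j_{\mathcal A}$ lies below every non-negative solution on~$Y$. By elliptic regularity, the limit~$\varphi_{\mathcal A}$ is a smooth solution, and it is the smallest non-negative one.

Only finitely many~$V_A$ are non-zero on~$Y_j$. Hence $\varphi^j_{\mathcal A} = \sum_{A \in \mathcal A} \varphi^j_A$, and this identity passes to the limit by monotone convergence. Finally, $V_A \neq 0$ implies~$\varphi_A \neq 0$, and the strong maximum principle gives~$\varphi_A > 0$.
\end{proof}

By minimality, the family~$(\varphi_A)_A$ depends equivariantly on~$u$. By its construction as a limit, it depends measurably on~$u$.

\subsection{The Bochner argument}

A single function~$\varphi_A$ is not stationary, so Lemma~\ref{lem:stokes} does not apply to it. We therefore add up all of them with random signs.

\begin{prop}\label{prop:bochner}
Almost surely, $\partial\varphi_A \wedge \partial G = 0$ on~$Y$ for every cluster~$A$.
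\end{prop}
\begin{proof}
Given~$u$, choose independent uniform signs~$\sigma_A \in \{\pm 1\}$, one for each cluster, and set
\[ \varphi \coloneqq \sum_A \sigma_A \varphi_A
   \quad\text{and}\quad
   T' \coloneqq \sum_A \sigma_A T_A. \]
The triple~$(u,\varphi,T')$ is stationary. By Lemma~\ref{lem:potential}, applied to the sets of clusters of either sign, $\varphi$ is smooth, $|\varphi| \leq 1$, and
\begin{equation}\label{eq:schroedinger}
  \Delta\varphi = \varphi V - \Lambda T'.
\end{equation}

\emph{Integrability.}
Near any point, $T'$ coincides with $T$ or~$-T$. So $T'$ is closed and moderate. The right hand side of~\eqref{eq:schroedinger} is bounded by~$2V$. Thus the interior $L^p$-estimates bound the $C^{1,1/2}$-norm of~$\varphi$ on a compact set by a constant times~$1 + \sup V$, the supremum being taken over a larger compact set. Inductively, the Schauder estimates bound each $C^k$-norm of~$\varphi$ by a polynomial in such norms of~$V$. Hence $\varphi$ is moderate.

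\emph{From the trace to the full form.}
Consider
\[ \tau \coloneqq \varphi T - T'
   \quad\text{and}\quad
   \beta \coloneqq dd^c\varphi - \tau. \]
Equation~\eqref{eq:schroedinger} says that $\Lambda\beta = 0$. At each point, $\tau$ is a multiple of~$\Theta$, and $\Theta \wedge \Theta = 0$. Hence $\tau \wedge \tau = 0$.

Since $dd^c\varphi$, $T'$, and~$T$ are closed, Lemma~\ref{lem:stokes}~(i) gives
\begin{align*}
  \av{dd^c\varphi \wedge dd^c\varphi \wedge \omega^{n-2}} &= 0, \\
  \av{dd^c\varphi \wedge T' \wedge \omega^{n-2}} &= 0, \\
  \av{\varphi\, dd^c\varphi \wedge T \wedge \omega^{n-2}}
  &= -\av{d\varphi \wedge d^c\varphi \wedge T \wedge \omega^{n-2}}.
\end{align*}
Expanding the square, we obtain
\[ \av{\beta \wedge \beta \wedge \omega^{n-2}}
   = 2\,\av{d\varphi \wedge d^c\varphi \wedge T \wedge \omega^{n-2}}. \]
By Remark~\ref{rem:pointwise}, the integrand on the left is non-positive and the one on the right is non-negative. So both sides vanish. By Lemma~\ref{lem:stokes}~(ii) and Remark~\ref{rem:pointwise}~(i), almost surely $\beta = 0$, that is, $dd^c\varphi = \tau$.

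\emph{Proportionality.}
In particular, $dd^c\varphi \wedge \Theta = 0$. As $\Theta$ is closed, Lemma~\ref{lem:stokes}~(i) yields
\[ \av{d\varphi \wedge d^c\varphi \wedge \Theta \wedge \omega^{n-2}}
   = -\av{\varphi\, dd^c\varphi \wedge \Theta \wedge \omega^{n-2}} = 0. \]
By Lemma~\ref{lem:stokes}~(ii) and Remark~\ref{rem:pointwise}~(ii), almost surely $\partial\varphi \wedge \partial G = 0$.

\emph{Removing the signs.}
For almost every~$u$, the last identity holds for almost every choice of signs. Flipping one sign~$\sigma_A$ preserves the law of the signs. So the identity holds for two choices that differ only at~$A$. Subtracting gives $\partial\varphi_A \wedge \partial G = 0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

It remains to turn Proposition~\ref{prop:bochner} into infinite overlap. This works whenever the complex leaves are non-compact. Compact leaves occur only for groups of surface type.

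\subsection{Compact leaves}

We use the following two standard results. Recall that a meromorphic map is \emph{almost holomorphic} if the image of its indeterminacy locus is not the whole target.

\begin{thm}[Campana~\cite{Cam}, Koll\'ar~\cite{Kol}]\label{thm:campana}
Let $X$ be a compact connected K\"ahler manifold. There are a dominant almost holomorphic map~$p \colon X \dashrightarrow Q$ with connected general fibre to a compact complex manifold, and a countable union~$E$ of proper analytic subsets of~$X$, with the following property. An irreducible subvariety~$W \not\subset E$ is contracted by~$p$ if and only if the fundamental group of the normalisation of~$W$ has finite image in~$\pi_1(X)$.
\end{thm}

\begin{thm}[Catanese--Keum--Oguiso~\cite{CKO}]\label{thm:orbifold}
Let $p \colon X \to Q$ be a surjective holomorphic map with connected fibres from a compact K\"ahler manifold to a compact Riemann surface, and let $P$ be a smooth fibre. Equip~$Q$ with the orbifold structure given by the multiplicities of the fibres. Then the following sequence is exact:
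\[ \pi_1(P) \to \pi_1(X) \to \pi_1^{\mathrm{orb}}(Q) \to 1. \]
\end{thm}

\begin{lem}\label{lem:leaves}
In the situation of Setup~\ref{setup:kaehler}, suppose that $\Gamma$ is not of surface type. Let $F \colon Y \to \C$ be a non-constant holomorphic function, let $z$ be a regular value of~$F$, and let $L$ be a connected component of~$F^{-1}(z)$. Then
\[ \int_L \omega^{n-1} = \infty. \]
\end{lem}
\begin{proof}
\emph{The leaf~$L$ is non-compact.}
Suppose that $L$ is compact. Then $F$ restricts to a proper submersion from a neighbourhood of~$L$ onto a disc. So a non-empty open subset of~$Y$ is covered by compact connected smooth hypersurfaces.

Let $p$ and~$E$ be as in Theorem~\ref{thm:campana}. We enlarge~$E$ so that every point outside~$E$ lies on a smooth connected fibre of~$p$ of the generic dimension. One of our compact hypersurfaces projects to an irreducible hypersurface~$W \not\subset E$ of~$X$. As $W$ has a compact lift to~$Y$, the fundamental group of its normalisation has finite image in~$\Gamma$. Hence $W$ is contracted by~$p$, and $\dim Q \leq 1$. Since $\Gamma$ is infinite, $X$ itself is not contracted. Thus $Q$ is a curve.

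An almost holomorphic map to a curve is holomorphic, because the image of a point of indeterminacy would be the whole curve. By Theorem~\ref{thm:campana}, the fundamental group of a very general fibre has finite image in~$\Gamma$. By Theorem~\ref{thm:orbifold}, $\Gamma$ is of surface type, which is a contradiction.

\emph{The volume is infinite.}
As $X$ is compact, Lelong's lower bound for the volume of analytic sets~\cite{Chi} is uniform: there is a~$c > 0$ such that the part of~$L$ in the unit ball around any point of~$L$ has volume at least~$c$. Being closed and non-compact, $L$ contains infinitely many points whose unit balls are pairwise disjoint.
\end{proof}

\subsection{Sparse connected subsets of K\"ahler groups}

\begin{thm}[sparse connected subsets]\label{thm:sparse}
Let $\Gamma$ be an infinite K\"ahler group that does not have property~\textup{(T)} and is not of surface type. Then $\Gamma$ is cheaply connected.
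\end{thm}
\begin{proof}
Write $\Gamma = \pi_1(X)$ with $X$ compact K\"ahler. As $\Gamma$ is not of surface type, $X$ has complex dimension at least~$2$. So we are in the situation of Setup~\ref{setup:kaehler}. Let $\varepsilon \in (0,1/2)$, and consider the objects of Setup~\ref{setup:tower} and Lemma~\ref{lem:potential}.

Let $\nu$ be the random measure on~$Y$ given by the non-negative form~$\Theta \wedge \omega^{n-1}$. For~$\gamma \in \Gamma$ and distinct clusters $A$,~$A'$ of~$B$, we set
\[ w_\gamma(\{A,A'\}) \coloneqq \int_{\gamma D} \varphi_A \cdot \varphi_{A'} \; d\nu. \]
The pair~$(B,w)$ is stationary, and $B$ is almost surely non-empty (Proposition~\ref{prop:tower}). We verify the two hypotheses of Proposition~\ref{prop:overlap}.

\emph{Finite expectation.}
Since $\sum_A \varphi_A \leq 1$, we have $\sum_\pi w_1(\pi) \leq \nu(D)$. This has finite expectation because $\Theta$ is moderate.

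\emph{Infinite overlap.}
Fix a sample for which $G$ is non-constant and pluriharmonic and for which the conclusion of Proposition~\ref{prop:bochner} holds. As $Y$ is simply connected, $G$ is the real part of a holomorphic function~$F \colon Y \to \C$. Then
\[ \partial G = \tfrac12\, dF
   \quad\text{and}\quad
   \Theta = \tfrac{i}{2}\, dF \wedge d\bar F. \]
So $\Theta$ is the pull-back under~$F$ of the area form~$da$ of~$\C$.

Let $z \in F(Y)$ be a regular value and let $L$ be a component of~$F^{-1}(z)$. By Proposition~\ref{prop:bochner}, $\partial\varphi_A$ is a multiple of~$dF$ at each point of~$L$. So $\partial\varphi_A$ vanishes on the tangent bundle of~$L$, and so does its conjugate~$\bar\partial\varphi_A$. Hence $\varphi_A$ is constant on~$L$, and the constant is positive by Lemma~\ref{lem:potential}. The same applies to~$\varphi_{A'}$. Lemma~\ref{lem:leaves} gives
\[ \int_{F^{-1}(z)} \varphi_A \cdot \varphi_{A'} \cdot \omega^{n-1} = \infty. \]
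The set~$F(Y)$ is open, and by Sard's theorem almost all of its points are regular values. Integrating along the fibres of~$F$, we obtain
\[ \sum_{\gamma \in \Gamma} w_\gamma(\{A,A'\})
   \geq \int_Y \varphi_A \cdot \varphi_{A'} \; d\nu
   = \int_{\C} \biggl( \int_{F^{-1}(z)} \varphi_A \cdot \varphi_{A'} \cdot \omega^{n-1} \biggr) da(z)
   = \infty. \]

\emph{Conclusion.}
By Proposition~\ref{prop:overlap} and Proposition~\ref{prop:tower}~(iii), for every~$\delta > 0$ there is a stationary, almost surely non-empty and connected set~$C \subset \Gamma$ with
\[ \Prob(1 \in C) \leq \varepsilon \cdot (2 + \E \osc_D G) + \delta \cdot \E\,\nu(D). \]
Both expectations are finite and do not depend on $\varepsilon$ or~$\delta$. So the right hand side can be made arbitrarily small.
\end{proof}

\subsection{Cost}

\begin{thm}[Hutchcroft--Pete~\cite{HP}]\label{thm:HP}
Every countable infinite group with property~\textup{(T)} has cost~$1$.
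\end{thm}

\begin{thm}[cost]\label{thm:cost}
Let $\Gamma$ be an infinite K\"ahler group. Then $\cost(\Gamma) = 1 + \ltb(\Gamma)$. If $\Gamma$ is not of surface type, then $\cost(\Gamma) = 1$.
\end{thm}
\begin{proof}
Suppose first that $\Gamma$ is not of surface type. If $\Gamma$ has property~(T), then $\cost(\Gamma) = 1$ by Theorem~\ref{thm:HP}. Otherwise, $\cost(\Gamma) = 1$ by Theorem~\ref{thm:sparse} and Proposition~\ref{prop:cheapcost}. In both cases, \eqref{eq:gab} gives~$\ltb(\Gamma) = 0$.

Now suppose that $\Gamma$ is of surface type. Modulo a finite normal subgroup, it contains the fundamental group~$\Pi$ of a closed orientable surface of genus~$g \geq 1$ with finite index. In particular, $\Gamma$ is measure equivalent to~$\Pi$. We have
\[ \cost(\Pi) - 1 = 2g - 2 = \ltb(\Pi), \]
and under measure equivalence both $\cost - 1$ and~$\ltb$ are multiplied by the index of the coupling~\cite{Gab00,Gab02}. So the equality holds for~$\Gamma$ as well.
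\end{proof}

\section{Consequences and examples}\label{sec:examples}

We translate the result into the language of measured embeddings and list some groups to which it applies.

\subsection{Measured embedding dimension}

The invariant~$\medim_1^{\Z}(\alpha)$ is the infimum of the dimensions in degree~$1$ of the marked projective complexes over~$L^\infty(\alpha,\Z) * \Gamma$ that receive an $\alpha$-embedding~\cite[Section~1.1]{LLMSU}. For an infinite group~$\Gamma$ of type~$\mathrm{FP}_2$ and any standard action~$\alpha$, one has~\cite[Theorems~1.3 and~1.12]{LLMSU}
\begin{equation}\label{eq:sandwich}
  \ltb(\Gamma) \leq \medim_1^{\Z}(\alpha) \leq \cost(\alpha) - 1.
\end{equation}

\begin{cor}\label{cor:medim}
Every infinite K\"ahler group~$\Gamma$ has a standard action~$\alpha$ for which both inequalities in~\eqref{eq:sandwich} are equalities.
\end{cor}
\begin{proof}
Choose standard actions~$\alpha_j$ with~$\cost(\alpha_j) \to \cost(\Gamma)$, and let $\alpha$ be their diagonal product. A graphing for~$\alpha_j$ pulls back to a graphing for~$\alpha$ of the same cost. Hence $\cost(\alpha) = \cost(\Gamma)$. K\"ahler groups are finitely presented, so \eqref{eq:sandwich} applies, and its outer terms agree by Theorem~\ref{thm:cost}.
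\end{proof}

\subsection{Examples}

\begin{ex}[aspherical manifolds]\label{ex:aspherical}
Let $X$ be an aspherical compact K\"ahler manifold of complex dimension~$n \geq 2$. Then $\pi_1(X)$ is torsion-free of cohomological dimension~$2n \geq 4$, so it is infinite and not of surface type. By Theorem~\ref{thm:cost}, $\cost(\pi_1(X)) = 1$. This applies to all compact K\"ahler manifolds of non-positive sectional curvature in these dimensions, in particular to those of Mostow--Siu~\cite{MS} and Deraux~\cite{Der}.
\end{ex}

\begin{ex}[measure equivalence]\label{ex:ME}
Since $\cost - 1$ and~$\ltb$ scale in the same way under measure equivalence, equality in~\eqref{eq:gab} holds for every countable group that is measure equivalent to an infinite K\"ahler group. For~$n \geq 2$, this recovers the fact that all lattices in~$\mathrm{PU}(n,1)$ have cost~$1$, with no appeal to the cohomology of arithmetic groups.
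\end{ex}

\begin{thebibliography}{LLMSU25}

\bibitem[ABR92]{ABR}
D.~Arapura, P.~Bressler, M.~Ramachandran,
\emph{On the fundamental group of a compact K\"ahler manifold},
Duke Math.\ J.\ 68 (1992).

\bibitem[Cam94]{Cam}
F.~Campana,
\emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes},
Bull.\ Soc.\ Math.\ France 122 (1994).

\bibitem[CKO03]{CKO}
F.~Catanese, J.~Keum, K.~Oguiso,
\emph{Some remarks on the universal cover of an open K3 surface},
Math.\ Ann.\ 325 (2003).

\bibitem[Chi89]{Chi}
E.~M.~Chirka,
\emph{Complex analytic sets},
Kluwer, 1989.

\bibitem[CW80]{CW}
A.~Connes, B.~Weiss,
\emph{Property T and asymptotically invariant sequences},
Israel J.\ Math.\ 37 (1980).

\bibitem[Del10]{Del}
T.~Delzant,
\emph{L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes},
Math.\ Ann.\ 348 (2010).

\bibitem[Der05]{Der}
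M.~Deraux,
\emph{A negatively curved K\"ahler threefold not covered by the ball},
Invent.\ Math.\ 160 (2005).

\bibitem[FMW23]{FMW}
M.~Fr\k{a}czyk, S.~Mellick, A.~Wilkens,
\emph{Poisson--Voronoi tessellations and fixed price in higher rank},
arXiv:2307.01194.

\bibitem[FV21]{FV}
S.~Friedl, S.~Vidussi,
\emph{Virtual algebraic fibrations of K\"ahler groups},
Nagoya Math.\ J.\ 243 (2021).

\bibitem[Gab00]{Gab00}
D.~Gaboriau,
\emph{Co\^ut des relations d'\'equivalence et des groupes},
Invent.\ Math.\ 139 (2000).

\bibitem[Gab02]{Gab02}
D.~Gaboriau,
\emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes},
Publ.\ Math.\ IH\'ES 95 (2002).

\bibitem[Gro89]{Gro}
M.~Gromov,
\emph{Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne},
C.~R.\ Acad.\ Sci.\ Paris S\'er.~I 308 (1989).

\bibitem[GS92]{GS}
M.~Gromov, R.~Schoen,
\emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one},
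Publ.\ Math.\ IH\'ES 76 (1992).

\bibitem[HP20]{HP}
T.~Hutchcroft, G.~Pete,
\emph{Kazhdan groups have cost~$1$},
Invent.\ Math.\ 221 (2020).

\bibitem[Kol93]{Kol}
J.~Koll\'ar,
\emph{Shafarevich maps and plurigenera of algebraic varieties},
Invent.\ Math.\ 113 (1993).

\bibitem[KS97]{KS}
N.~Korevaar, R.~Schoen,
\emph{Global existence theorems for harmonic maps to non-locally compact spaces},
Comm.\ Anal.\ Geom.\ 5 (1997).

\bibitem[Lac05]{Lac}
M.~Lackenby,
\emph{Expanders, rank and graphs of groups},
Israel J.\ Math.\ 146 (2005).

\bibitem[LLMSU25]{LLMSU}
K.~Li, C.~L\"oh, M.~Moraschini, R.~Sauer, M.~Uschold,
\emph{The cheap embedding principle: Dynamical upper bounds for homology growth},
arXiv preprint, August 2025.

\bibitem[Mok95]{Mok}
N.~Mok,
\emph{Harmonic forms with values in locally constant Hilbert bundles},
J.\ Fourier Anal.\ Appl., special issue (1995).

\bibitem[MS80]{MS}
G.~D.~Mostow, Y.-T.~Siu,
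\emph{A compact K\"ahler surface of negative curvature not covered by the ball},
Ann.\ of Math.\ 112 (1980).

\bibitem[NR95]{NR}
T.~Napier, M.~Ramachandran,
\emph{Structure theorems for complete K\"ahler manifolds and applications to bundles},
Geom.\ Funct.\ Anal.\ 5 (1995).

\bibitem[Sim93]{Sim}
C.~Simpson,
\emph{Lefschetz theorems for the integral leaves of a holomorphic one-form},
Compositio Math.\ 87 (1993).

\bibitem[Siu80]{Siu}
Y.-T.~Siu,
\emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds},
Ann.\ of Math.\ 112 (1980).

\end{thebibliography}

\end{document}
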